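# Orientations of curve systems and the systolic inequality for Finsler surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that a map of face-width $k$ has at least $2k^2$ edges on every closed surface other than the sphere and the projective plane. The proof compares two orientations with prescribed outdegrees in the universal cover. We deduce that every closed reversible Finsler surface other than the sphere has Holmes–Thompson area at least $2/\pi$ times the square of its systole. On the Klein bottle this constant is optimal, which settles a conjecture of Sabourau and Yassine.

## Introduction

Systolic inequalities bound the area of a surface in terms of its systole, the length of a shortest non-contractible closed curve. For Riemannian metrics, the optimal inequality is known on the torus and the projective plane [13], and on the Klein bottle [1]. Gromov [6] proved that $\mathrm{area}\ge\frac34\,\mathrm{sys}^2$ on every surface of non-positive Euler characteristic, and that the optimal constant tends to infinity with the genus.

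For reversible Finsler metrics and the Holmes–Thompson area, the inequality
$$\mathrm{area}\ \ge\ \frac2\pi\,\mathrm{sys}^2 \tag{1}$$
was proved by Ivanov [9] on the projective plane and by Sabourau [15] on the torus. It is optimal in both cases. Sabourau and Yassine [16] proved it for Klein bottles of revolution and conjectured it for all Finsler Klein bottles. To our knowledge, the best general bounds so far come from the Riemannian metric given by the John ellipses, at the cost of a factor $2/\pi$. This gives $4\sqrt2/\pi^2\approx0.573$ on the Klein bottle and $3/(2\pi)\approx0.477$ in general (more for large genus), whereas $2/\pi\approx0.637$.

We prove (1) on every closed surface other than the sphere, as a consequence of a result on maps. The minimum number of edges of a map of face-width $k$ is $2k^2-k$ on the projective plane [11, 14] (see Part I) and $2k^2$ on the torus [17]. We show that the bound $2k^2$ holds on all remaining surfaces of positive Euler genus, and that it is attained on the Klein bottle (see Part III).

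The method has points in common with the work of Gonçalves, Knauer and Lévêque on Schnyder woods in higher genus, as presented in [10]. There, a labeling is read as an orientation with prescribed outdegrees, it is studied in the universal cover, and the difference of two homologous orientations is split into edge-disjoint level subgraphs. We compare two orientations of a 4-regular graph in which every vertex has outdegree two (see Part II). Level subgraphs provide half of the vertices that we need. The other half is obtained by letting one orientation vary and averaging, and this is the main new step.

Finally we approximate a Finsler metric by a system of curves, following an idea of Cossarini [2], and obtain (1) (see Part IV).

# Part I. Projective case

## 1. From maps to systems of curves

All surfaces are connected, compact and without boundary. They may be non-orientable. A *map* is an embedded graph whose faces are open disks. On a surface other than the sphere, its *face-width* is the minimum number of times a non-contractible closed curve meets it.

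**Definition 1 (System of curves).** A *system of curves* $\mathcal C$ is a finite family of closed curves whose multiple points are finitely many transversal double points, called *crossings*. Their number is denoted $\mathrm{cr}(\mathcal C)$. The *width* of $\mathcal C$ is the minimum number of intersections, counted with multiplicity, between $\mathcal C$ and a non-contractible closed curve avoiding the crossings.

**Lemma 1.** *A map with $m$ edges and face-width $k$ yields a system of curves with $m$ crossings and width at least $2k$.*

*Proof.* The medial graph of the map is 4-regular with $m$ vertices. Going straight through each vertex turns it into a system of curves. Its faces correspond to the vertices and faces of the map, and the two kinds alternate across its edges. So a closed curve crossing the medial graph $\ell$ times is homotopic to a curve meeting the map $\ell/2$ times. □

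## 2. Decomposition and the projective plane

For closed curves $C,D$, let $\mathrm{mincr}(C,D)$ be the minimum number of intersections between curves freely homotopic to $C$ and $D$. For an embedded graph $G$, let $\mathrm{mincr}(G,D)$ be the minimum number of intersections between $G$ and a curve freely homotopic to $D$ that avoids the vertices. Intersections are counted with multiplicity.

We need the following theorem of de Graaf and Schrijver, which holds on orientable and non-orientable surfaces.

**Theorem 1 ([5]).** *The edges of an Eulerian graph $G$ embedded in a surface can be partitioned into closed walks $C_1,\dots,C_r$ such that $\mathrm{mincr}(G,D)=\sum_i\mathrm{mincr}(C_i,D)$ for every closed curve $D$.*

**Lemma 2.** *If $\mathcal C$ has width at least $2k$, then there is a system of non-contractible curves $C_1,\dots,C_r$, with at most $\mathrm{cr}(\mathcal C)$ crossings, such that $\sum_i\mathrm{mincr}(C_i,D)\ge2k$ for every non-contractible closed curve $D$.*

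*Proof.* Apply Theorem 1 to the union of the curves of $\mathcal C$. At each crossing of $\mathcal C$, the two passages of the walks either cross or can be pulled apart. Contractible walks contribute zero to the sum and are discarded. □

This gives the projective case, which is due to Lins.

**Proposition 1 ([11]).** *On the projective plane, a system of width at least $2k$ has at least $2k^2-k$ crossings.*

*Proof.* Any two non-contractible closed curves satisfy $\mathrm{mincr}=1$. So Lemma 2 gives at least $2k$ curves that pairwise cross. □

# Part II. Orientations in the plane

## 3. Arrangements and labelings

A *line* is a simple curve in the plane that tends to infinity in both directions. It splits the plane into two *sides*. An *arrangement* is a locally finite family of lines whose multiple points are transversal double points and whose faces are bounded. Two lines may cross several times.

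We view an arrangement as an infinite 4-regular plane graph. Let $d$ be the distance between faces in the dual graph. Every ball for $d$ is finite.

A *labeling* is a function from the faces to $\mathbb Z$ that changes by exactly one across each edge. Directing each edge so that the larger label is on its left gives an orientation in which every vertex has outdegree two. This is the usual correspondence with height functions [12], also used for systems of curves in [3]. The dual graph is bipartite, so the distance from a fixed face is a labeling.

**Definition 2 (Taut arrangement).** An arrangement is *$k$-taut* if every shortest dual path of length at most $k+1$ crosses each line at most once.

In a $k$-taut arrangement, if $d(x,y)\le k+1$, then $d(x,y)$ is the number of lines separating $x$ from $y$.

**Definition 3 (Baseline).** A *baseline* of an arrangement is an additional line $\Gamma$ that avoids the vertices and crosses each line of the arrangement at most once.

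In the rest of this part, we consider an integer $k\ge1$ and a $k$-taut arrangement with a baseline $\Gamma$. Let $(u_s)_{s\in\mathbb Z}$ be the faces met by $\Gamma$, in order. Let $w_s$ be the line crossed between $u_s$ and $u_{s+1}$. These lines are distinct, so $d(u_s,u_{s'})=|s-s'|$.

We choose a *positive side* for each line. For $w_s$ it is the side containing $u_{s+1}$, and for the other lines it is arbitrary. Let $b$ be the labeling with $b(u_0)=0$ that increases by one whenever a line is crossed toward its positive side. Then $b(u_s)=s$. For each $s$, let $f_s$ be the labeling $d(u_s,\cdot)$.

An edge is *$s$-agreeing* if it has the same direction in the orientations of $b$ and $f_s$. A vertex is *$s$-mixed* if its two edges on one line are $s$-agreeing and its two edges on the other line are not. For a vertex $c$, let $\delta_s(c)$ be the minimum of $f_s$ over the faces incident to $c$.

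## 4. Comparing two orientations

We first count mixed vertices. The argument is a discrete form of the classical lower bound on the area of a ball (see [8]). It uses level subgraphs, like the decomposition of $0$-homologous oriented subgraphs in [10].

**Lemma 3.** *Let $H$ be a side of $\Gamma$, and let $s\in\mathbb Z$ and $R\ge0$ be integers. Then $H$ contains at least $R(R+1)/2$ vertices $c$ that are $s$-mixed and satisfy $\delta_s(c)<R$.*

*Proof.* The labelings $f_s$ and $b-s$ both vanish at $u_s$. So they have the same parity, and $|b-s|\le f_s$. Hence
$$p=\frac{f_s+(b-s)}2\qquad\text{and}\qquad q=\frac{f_s-(b-s)}2$$
are non-negative integers with $p+q=f_s$. Across an $s$-agreeing edge, $p$ changes by one and $q$ is constant. Across any other edge, $q$ changes by one and $p$ is constant. For $i\ge0$, the pair $(p,q)$ equals $(i,0)$ at $u_{s+i}$ and $(0,i)$ at $u_{s-i}$.

Fix $i,j\ge0$. Let $T$ be the set of edges separating a face with $p\le i$ from a face with $p>i$. Every vertex has even degree in $T$. The baseline crosses exactly one edge of $T$, the one between $u_{s+i}$ and $u_{s+i+1}$. So this edge starts an infinite trail of $T$ whose subsequent vertices are all in $H$.

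The two faces incident to an edge $e$ of $T$ have the same value of $q$, which we denote $q(e)$. This value is $0$ on the first edge of the trail. It tends to infinity along the trail, since balls are finite.

Consider two consecutive edges $e,e'$ of the trail, meeting at a vertex $c$. If they belong to different lines, they share a face, so $q(e)=q(e')$. If they belong to the same line, each of the two other edges at $c$ separates a face of $e$ from a face of $e'$. So $|q(e)-q(e')|\le1$, and $c$ is $s$-mixed when equality holds.

Thus the trail passes from $q=j$ to $q=j+1$ at some $s$-mixed vertex $c$ of $H$. On the four faces around $c$, the pair $(p,q)$ takes the values $\{i,i+1\}\times\{j,j+1\}$. So $c$ determines $(i,j)$, and $\delta_s(c)=i+j$. There are $R(R+1)/2$ pairs with $i+j<R$. □

## 5. Moving the base face

We now count the vertices that are not mixed. Here we do not obtain a bound for each $s$, but only on average.

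**Lemma 4.** *Let $H$ be a side of $\Gamma$, and let $0\le R\le k$ and $L\ge2k$ be integers. There are at least $(L-2k)R(R+1)/2$ pairs $(c,s)$ such that $c$ is a vertex of $H$, $1\le s\le L$, $\delta_s(c)<R$, and $c$ is not $s$-mixed.*

*Proof.* We first prove the following.

**Claim 1.** *Suppose that $\delta_s(c)<R$. If $u_s$ is on the negative side of both lines through $c$, or on the positive side of both, then $c$ is not $s$-mixed.*

*Proof.* The faces around $c$ are at distance at most $R+1\le k+1$ from $u_s$. So on these faces, $f_s$ counts the lines that separate them from $u_s$. Therefore an edge at $c$ on a line $w$ is $s$-agreeing if and only if $u_s$ is on the negative side of $w$. ◇

For $j\in\mathbb Z$, let $c_{j,0},c_{j,1},\dots$ be the vertices of $w_j$ in $H$, in order from $\Gamma$. Consider $c=c_{j,t}$ with $t<R$. Following $w_j$ on either of its sides shows that $\delta_j(c)\le t$ and $\delta_{j+1}(c)\le t$.

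Let $w'$ be the other line through $c$. The faces $u_j$ and $u_{j+1}$ are on the same side of $w'$. Recall that $\Gamma$ crosses a line only from its negative side to its positive side. We consider two cases.

- *$u_j$ is on the negative side of $w'$.* Then for every $s\le j$, the face $u_s$ is on the negative side of both $w_j$ and $w'$, and $\delta_s(c)\le t+(j-s)$. We assign to $(j,t)$ the pairs $(c,s)$ with $j-(R-t)<s\le j$.
- *$u_j$ is on the positive side of $w'$.* Then for every $s>j$, the face $u_s$ is on the positive side of both lines, and $\delta_s(c)\le t+(s-j-1)$. We assign to $(j,t)$ the pairs $(c,s)$ with $j<s\le j+(R-t)$.

In both cases $R-t$ pairs are assigned. They satisfy $\delta_s(c)<R$, and by Claim 1 the vertex $c$ is not $s$-mixed.

No pair is assigned twice. Indeed, lines are simple, so this could only happen at a crossing $c$ of two lines $w_j$ and $w_i$ with $j<i$. The face $u_j$ is on the negative side of $w_i$, so the pairs coming from $w_j$ have $s\le j$. The face $u_i$ is on the positive side of $w_j$, so the pairs coming from $w_i$ have $s>i$.

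Each $j$ thus receives $\sum_{t<R}(R-t)=R(R+1)/2$ pairs. When $k\le j\le L-k$, they all satisfy $1\le s\le L$. □

Combining the two counts gives the following.

**Proposition 2.** *A $k$-taut arrangement with a baseline has a face $u$ such that at least $4k^2$ edges have both incident faces at distance at most $k$ from $u$.*

*Proof.* Let $N_s(R)$ be the number of vertices $c$ with $\delta_s(c)<R$. Lemmas 3 and 4, applied to both sides of $\Gamma$, give
$$\sum_{s=1}^{L}N_s(R)\ \ge\ 2(L-2k)\,R(R+1)\qquad\text{for }0\le R\le k.$$
Adding the cases $R=k-1$ and $R=k$, we obtain
$$\sum_{s=1}^L\big(N_s(k-1)+N_s(k)\big)\ \ge\ 4k^2(L-2k).$$
Take $L>8k^3$. Since the terms are integers, some $s$ satisfies $N_s(k-1)+N_s(k)\ge4k^2$.

Let $E$ be the set of edges with both faces at distance at most $k$ from $u_s$. A vertex with $\delta_s\le k-2$ has its four edges in $E$. A vertex with $\delta_s=k-1$ has at least two edges in $E$, those of a nearest face. So
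$$2|E|\ \ge\ 4N_s(k-1)+2\big(N_s(k)-N_s(k-1)\big)\ \ge\ 8k^2.\qquad\square$$

# Part III. Generalization to other surfaces

In Sections 6 and 7, $\Sigma$ is a surface of non-positive Euler characteristic and $\mathcal C$ is a system of width at least $2k\ge2$ on $\Sigma$. We replace $\mathcal C$ by a system whose lift satisfies the hypotheses of Proposition 2.

## 6. Geodesics in the universal cover

Fix a metric of constant curvature on $\Sigma$. The universal cover is the Euclidean or the hyperbolic plane, and the group $\Pi$ of deck transformations acts freely on it by isometries.

Let $C_1,\dots,C_r$ be given by Lemma 2. For each $C_i$, choose a closed geodesic homotopic to it. This geodesic runs $n_i$ times around a primitive closed geodesic $A_i$. Let $\mathcal A$ be the set of the $A_i$, taken without direction. For $A\in\mathcal A$, we define:

- $n_A$ as the sum of the $n_i$ with $A_i=A$;
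- $o_A$ as the number of $i$ with $A_i=A$ and $n_i$ odd if $A$ is one-sided, and $o_A=0$ otherwise.

The lifts of the elements of $\mathcal A$ are called *axes*. An axis covering $A$ has *weight* $n_A$. Two axes cross at most once. An element of $\Pi$ preserving a pair of crossing axes fixes their common point, so it is the identity. Let $N$ be the sum, over the $\Pi$-orbits of unordered pairs of crossing axes, of the product of the two weights.

The next lemma is the usual count of forced intersections (see [4]).

**Lemma 5.** *We have $\mathrm{cr}(\mathcal C)\ge N+\sum_{A\in\mathcal A}\binom{o_A}2$.*

*Proof.* By Lemma 2, it suffices to find that many crossings of the $C_i$. Lifting the homotopies associates to each lift of a curve $C_i$ an axis at bounded distance from it. An axis of weight $n_A$ is associated to exactly $n_A$ lifts.

Two lifts whose axes cross must intersect. There are $N$ orbits of such pairs of lifts, and different orbits give different crossings on $\Sigma$.

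Now let $A$ be one-sided, and let $g$ generate the stabilizer of an axis covering $A$. The quotient of the plane by $\langle g\rangle$ is a Möbius band. The $o_A$ curves counted in the definition of $o_A$ lift to one-sided closed curves of this band, so any two of these lifts intersect. This gives $\binom{o_A}2$ crossings. They come from lifts with the same axis, so they were not counted before. □

Consider a closed geodesic $D$, a lift $\ell$ of $D$, and the element $g\in\Pi$ that moves $\ell$ along itself by one turn of $D$. Let $\lambda(D)$ be the total weight of the $\langle g\rangle$-orbits of axes crossing $\ell$. This is the number of transversal intersections of $D$ with the geodesics chosen for the $C_i$.

**Lemma 6.** *Every closed geodesic $D$ satisfies $\lambda(D)\ge2k$, except possibly when $D$ runs once around a one-sided $A\in\mathcal A$. In that case, $\lambda(A)+o_A\ge2k$ and $\lambda(A)\ge k$.*

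*Proof.* Represent each $C_i$ by its geodesic. If $D$ does not run along an element of $\mathcal A$, all its intersections with the $C_i$ are transversal. So $2k\le\sum_i\mathrm{mincr}(C_i,D)\le\lambda(D)$. If $D$ is two-sided and runs along an element of $\mathcal A$, the same holds after pushing $D$ slightly to one side.

Let $A\in\mathcal A$ be one-sided. Applying the two-sided case to $A$ traversed twice gives $\lambda(A)\ge k$. So a geodesic running at least three times around $A$ has $\lambda\ge2k$.

It remains to consider $D=A$. We push off $A$ every $C_i$ with $A_i=A$. Besides the intersections counted by $\lambda(A)$, this leaves no intersection if $n_i$ is even and one if $n_i$ is odd. So $2k\le\lambda(A)+o_A$. □

## 7. Straightening a system of curves

We build a system $\mathcal C'$ as follows.

1. Perturb the geodesics of $\mathcal A$ near their multiple points so that only double points remain. Any two passages through such a point still cross exactly once.
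2. Replace each $A$ by a thin band carrying $n_A$ parallel strands.
3. If $A$ is one-sided, then $n_A-o_A$ is even. In a short piece of its band, away from all crossings of bands, reverse the order of the $o_A$ middle strands, so that any two of them cross exactly once.

The band of a one-sided $A$ is a Möbius band. After step 3, each middle strand closes up after one turn, and the other strands close up after two turns.

In the universal cover, an axis of weight $n_A$ carries $n_A$ lines. Lines of different axes cross once if their axes cross, and are disjoint otherwise. Lines of the same axis are disjoint, except that two middle lines cross once per turn of $A$.

**Lemma 7.** *The system $\mathcal C'$ has at most $\mathrm{cr}(\mathcal C)$ crossings and width at least $2k$. Its lift is a $k$-taut arrangement that has a baseline.*

*Proof.* By construction, $\mathrm{cr}(\mathcal C')=N+\sum_A\binom{o_A}2$. So the first assertion follows from Lemma 5.

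Consider a non-contractible closed curve $D'$, homotopic to a closed geodesic $D$, and let $\ell$ and $g$ be as in the definition of $\lambda(D)$. A $g$-invariant lift of $D'$ stays at bounded distance from $\ell$. So it meets every line whose axis crosses $\ell$. Hence $D'$ meets $\mathcal C'$ at least $\lambda(D)$ times. If $D$ runs once around a one-sided $A\in\mathcal A$, then $D'$ also meets each of the $o_A$ middle curves in the Möbius band obtained as the quotient by $\langle g\rangle$. By Lemma 6, the width is at least $2k$.

In particular, no face of $\mathcal C'$ contains a non-contractible closed curve. So the faces lift to bounded regions, and the lift of $\mathcal C'$ is an arrangement. A border of one lifted band crosses each line at most once, so it is a baseline.

Suppose for a contradiction that a shortest dual path of length at most $k+1$ crosses some line twice. Let $P$ be a minimal subpath whose first and last steps cross the same line $w$. Let $P^\circ$ be $P$ without these two steps, so that $|P^\circ|\le k-1$. Let $\sigma$ be the part of $w$ between the two points where $P$ crosses it. A line crossing $\sigma$ exactly once separates the two ends of $P^\circ$, so it is crossed by $P^\circ$. We consider two cases.

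- *No line crosses $\sigma$ twice.* Then $\sigma$ is crossed at most $|P^\circ|$ times. Following $\sigma$ joins the two ends of $P$ in at most $|P|-2$ steps, a contradiction.
- *Some line crosses $\sigma$ twice.* Then this line and $w$ are middle lines of the same axis, covering a one-sided $A$, and $\sigma$ contains a full turn of $A$. So at least $\lambda(A)$ lines of other axes cross $\sigma$, each of them once. By Lemma 6, we get $|P^\circ|\ge k$, a contradiction. □

## 8. Proof of the lower bound

We can now prove the main combinatorial result.

**Theorem 2.** *On a surface other than the sphere and the projective plane, a system of curves of width at least $2k$ has at least $2k^2$ crossings.*

*Proof.* We may assume that $k\ge1$. Let $\mathcal C'$ be given by Lemma 7, and apply Proposition 2 to its lift. We obtain a face $u$ and a set $E$ of at least $4k^2$ edges whose faces are at distance at most $k$ from $u$.

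Suppose that $E$ contains two edges $e$ and $ge$, where $g\in\Pi$ is not the identity. Let $x,y$ be the faces incident to $e$. Their distances to $u$ differ by one, so $d(u,x)+d(u,y)\le2k-1$. Similarly $d(u,gx)+d(u,gy)\le2k-1$. Hence
$$d(x,gx)+d(y,gy)\le4k-2.$$
But a dual path from a face to its image by $g$ projects to a non-contractible closed curve. So both terms are at least $2k$, a contradiction.

Thus the edges of $E$ have distinct projections on $\Sigma$. The 4-regular graph formed by $\mathcal C'$ has $2\,\mathrm{cr}(\mathcal C')$ edges, so $\mathrm{cr}(\mathcal C)\ge\mathrm{cr}(\mathcal C')\ge2k^2$. □

With Lemma 1, we obtain the following.

**Theorem 3.** *On a surface other than the sphere and the projective plane, a map of face-width $k$ has at least $2k^2$ edges.*

Theorem 3 is optimal on the Klein bottle for every $k\ge1$. Consider the group generated by
$$\tau(x,y)=(x+k,\,y-k)\qquad\text{and}\qquad\gamma(x,y)=(y+k,\,x+k).$$
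Its elements are the $\tau^i\gamma^j$. For $j$ even, this is a translation of $\ell_1$-length $2k\max(|i|,|j|)$. For $j$ odd, it changes $x+y$ by $2kj$. So every element other than the identity moves every point by at least $2k$ in the $\ell_1$ norm.

The quotient of the plane is a Klein bottle $K$, with a fundamental domain of Euclidean area $2k^2$. The unit grid projects to a bipartite quadrangulation of $K$ with $2k^2$ faces, whose shortest non-contractible closed walks have length $2k$. This quadrangulation is the vertex-face incidence graph of a map with $2k^2$ edges and face-width $k$.

# Part IV. Application to Finsler surfaces

## 9. From metrics to systems of curves

A *reversible Finsler metric* on a surface is a continuous choice of a norm $F$ on each tangent plane. In a chart, the density of the *Holmes–Thompson area* is $1/\pi$ times the area of the dual unit ball. For a Riemannian metric this is the usual area.

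Cossarini [2] showed how to approximate such metrics by systems of curves, and used this for filling problems. We give a proof of the version that we need.

**Lemma 8.** *Consider a reversible Finsler metric on a surface other than the sphere, and let $\varepsilon>0$. For every large enough $\nu$, there is a system of curves with at most $\nu^2(\frac\pi4\mathrm{area}+\varepsilon)$ crossings and width at least $\nu(\mathrm{sys}-\varepsilon)$.*

*Proof.* Let $\eta>0$ be small. Every norm on the plane is a limit of polygonal norms, and a polygonal norm is a sum of absolute values of linear forms. So there is a smooth triangulation in which each triangle $t_a$ lies in a convex chart $U_a$ carrying linear functions $\varphi_{a,1},\dots,\varphi_{a,r_a}$ such that
$$F\ \le\ \|\cdot\|_a:=\sum_i|d\varphi_{a,i}|\ \le\ (1+\eta)F\qquad\text{on }U_a.$$
The dual unit ball of $\|\cdot\|_a$ is a sum of segments, with area $4\sum_{i<j}|d\varphi_{a,i}\wedge d\varphi_{a,j}|$. Hence
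$$\sum_a\sum_{i<j}\int_{t_a}|d\varphi_{a,i}\wedge d\varphi_{a,j}|\ \le\ \frac\pi4(1+\eta)^2\,\mathrm{area}.$$

Choose closed disks $\Delta_a\subset U_a$, with smooth boundaries in general position, each containing $t_a$ in its interior. Let
$$I=\sum\int_{\Delta_a\cap\Delta_{a'}}|d\varphi_{a,i}\wedge d\varphi_{a',i'}|,$$
where the sum is over unordered pairs of distinct indices $(a,i)$, $(a',i')$. By taking the disks close to the triangles, we can ensure that $I\le\frac\pi4(1+\eta)^2\,\mathrm{area}+\eta$.

*Construction.* Choose independent uniform numbers $\theta_{a,i}\in[0,1]$. In $\Delta_a$, draw the segments on which $\nu\varphi_{a,i}\in\mathbb Z+\theta_{a,i}$. These segments have an even number of ends on $\partial\Delta_a$. Join consecutive ends in pairs by arcs of $\partial\Delta_a$. By Sard's theorem, the result is almost surely a system of curves.

*Crossings.* By the area formula, the expected number of crossings between segments is $\nu^2I$. The expected number of crossings on the boundaries of the disks is $O(\nu)$. So some choice has at most $\nu^2I+O(\nu)$ crossings. For $\eta$ small and $\nu$ large, this is the required bound.

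*Width.* Let $\rho>0$ be such that every closed ball of radius $\rho$ lies in some $\Delta_a$, and let $r=\max_a r_a$. Consider a non-contractible closed curve $D$ avoiding the crossings. Cut it into consecutive pieces, each ending when it first reaches distance $\rho$ from its starting point. Only the last piece may stop earlier.

A piece from $x$ to $y$ lies in some $\Delta_a$. It meets at least $\nu|\varphi_{a,i}(y)-\varphi_{a,i}(x)|-1$ segments for each $i$, hence at least $\nu\|y-x\|_a-r$ segments in total. It is homotopic to the straight segment from $x$ to $y$ in $U_a$, whose length is at most $\|y-x\|_a$.

Let $\Lambda$ be the sum of the numbers $\|y-x\|_a$ over all pieces. The straight segments form a curve homotopic to $D$, so $\Lambda\ge\mathrm{sys}$. Every piece except the last contributes at least $\rho$ to $\Lambda$, so there are at most $1+\Lambda/\rho$ pieces. For $\nu>r/\rho$, the number of intersections of $D$ with the system is therefore at least
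$$\nu\Lambda-r\Big(1+\frac\Lambda\rho\Big)\ \ge\ \Big(\nu-\frac r\rho\Big)\mathrm{sys}-r.$$
This is at least $\nu(\mathrm{sys}-\varepsilon)$ for $\nu$ large. □

## 10. The systolic inequality

**Theorem 4.** *Every reversible Finsler metric on a closed surface other than the sphere satisfies*
$$\mathrm{area}\ \ge\ \frac2\pi\,\mathrm{sys}^2,$$
*where the area is the Holmes–Thompson area. On the Klein bottle, equality is attained.*

*Proof.* Let $0<\varepsilon<\mathrm{sys}$. Consider the system of Lemma 8, and let $k=\lfloor\nu(\mathrm{sys}-\varepsilon)/2\rfloor$. By Proposition 1 and Theorem 2,
$$\nu^2\Big(\frac\pi4\,\mathrm{area}+\varepsilon\Big)\ \ge\ 2k^2-k.$$
Dividing by $\nu^2$ and letting $\nu$ tend to infinity gives $\frac\pi4\,\mathrm{area}+\varepsilon\ge\frac12(\mathrm{sys}-\varepsilon)^2$. The inequality follows as $\varepsilon$ tends to zero.

For equality, consider the Klein bottle $K$ of Section 8 with the $\ell_1$ norm. Its systole is $2k$. The dual unit ball has area $4$, so the area of $K$ is $8k^2/\pi$. □

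Theorem 4 confirms the conjecture of Sabourau and Yassine [16]. The projective plane, the torus and the Klein bottle thus have the same optimal constant, and no other non-simply connected closed surface has a smaller one.

## Conclusion

Comparing two orientations in the universal cover gives one argument for all surfaces of non-positive Euler characteristic. The resulting bounds are exact on the torus and the Klein bottle. They do not depend on the genus, so they are not optimal when the genus is large [6], and we do not know the exact constant for any surface of negative Euler characteristic.

An improvement in this direction would already be interesting for Riemannian metrics. By Lemma 8, a bound of $ck^2$ crossings for systems of width $2k$ implies $\mathrm{area}\ge\frac c\pi\,\mathrm{sys}^2$. Does one have $c\ge\pi\sqrt3/2\approx2.72$ on every orientable surface of genus at least three? This would give Loewner's inequality on all these surfaces, while it is known in genus two and in large genus (see [7]).

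Our proof also uses the symmetry of the norm in an essential way, since it represents lengths by numbers of crossings. We leave open the case of non-reversible metrics.
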